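\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\rr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}

\title{On the heating of a soft gas in uniform shear flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast a dilute gas heats up in uniform shear flow when its molecules interact through a soft potential. Consider the Boltzmann equation without angular cutoff, with kinetic exponent $-2\le\gamma<0$ and angular singularity of order $2s$, where $\gamma+2s>-1$. We show that the temperature of every weak solution grows like $t^{p}$, up to logarithms, with an explicit $p=p(\gamma,s)$. There is no restriction on the shear rate or on the size of the data. The bulk of the gas is slower than the thermal speed by a power of $t$, so the energy is carried by a vanishing fraction of the molecules. The proof rests on fast spreading by the shear in velocity space.
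\end{abstract}

\maketitle

\section{Introduction and Main Results}

A gas is in \emph{uniform shear flow} if its distribution function has the form $f(t,v-Kx_2e_1)$ with $K\ne0$. After a reflection and a change of units, which only multiply the collision kernel by a constant, $f(t,\cdot)$ is a probability density on $\rr^3$ solving
\begin{equation}\label{eq}
\pa_tf+v_2\pa_{v_1}f=Q(f,f),\qquad Q(f,f)=\int_{\rr^3}\int_{\mathbb S^2}B\,(f'f'_*-ff_*)\,d\sigma\,dv_* .
\end{equation}
Here $u=v-v_*$, the outgoing velocities are $v',v_*'=\frac12(v+v_*\pm|u|\sigma)$, and $\theta$ is the angle between $u$ and $\sigma$. Thus a quadratic nonlinearity competes with an incompressible shear flow on an unbounded domain, the space of velocities. We write $a=-\gamma$ and consider the symmetrized non-cutoff kernels
\begin{equation}\label{kernel}
B=|u|^{-a}b(\theta),\qquad C^{-1}\theta^{-2-2s}\le b(\theta)\le C\theta^{-2-2s}\ \text{ on }(0,\tfrac\pi2],\qquad b=0\ \text{ on }(\tfrac\pi2,\pi],
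\end{equation}
with $0<s<1$, in the following two regimes.

\medskip\noindent
\textbf{(S1) Moderately soft regime:} $0<a<2s$.

\medskip\noindent
\textbf{(S2) Very soft regime:} $2s\le a<1+2s$ and $a\le2$.

\medskip\noindent
A repulsive force proportional to $|x|^{-\alpha}$ gives $a=\frac{5-\alpha}{\alpha-1}$ and $s=\frac1{\alpha-1}$. So (S1) contains the inverse power laws with $3<\alpha<5$, and (S2) those with $\frac73\le\alpha\le3$.

The shear does work on the gas. We normalize $\int vf_0\,dv=0$, which is preserved in time, and ask for the growth rate of the temperature
\[
\Theta(t):=\frac13\int_{\rr^3}|v|^2f(t,v)\,dv .
\]

\subsection{The Temperature}
The question goes back to Truesdell \cite{Tru} and Galkin \cite{Gal}. They treated Maxwell molecules ($\gamma=0$), for which the moment equations close and $\Theta$ grows exponentially. We refer to \cite{GS} for the physics, to \cite{Cer} for existence of solutions with hard potentials, and to \cite{JNV1,BNV,DL1,K1} for self-similar profiles when $\gamma=0$. For hard potentials ($\gamma>0$), James--Nota--Vel\'azquez \cite{JNV2} predicted a Maxwellian with $\Theta\sim t^{2/\gamma}$. This was proved in perturbative settings by Kepka \cite{K2} and Duan--Liu \cite{DL2}.

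For soft potentials, heating makes collisions rarer, and there is no equilibrium to perturb around. This regime was studied formally in \cite{JNV3}, where collisions are predicted to become negligible when $\gamma<-1$, so that speeds grow linearly in $t$. Non-Maxwellian asymptotic profiles were later derived by Miele--Nota--Vel\'azquez \cite{MNV} for a linear model and by Nota--Vel\'azquez \cite{NV} for the nonlinear equation. See also \cite{CGN} for the Landau equation. We know of no earlier theorem that gives the growth exponent of $\Theta$ for any soft inverse power law. We obtain it here for all weak solutions.

To define these, let $\delta\varphi:=\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)$ and $\cA\varphi:=\frac12\int B\,\delta\varphi\,d\sigma$, with the azimuthal integration done first. Then $|\cA\varphi|\le C\|\nabla^2\varphi\|_\infty|u|^{2-a}$. We abbreviate
\[
\E_t[g]:=\iint g(v,v_*)f(t,v)f(t,v_*)\,dv\,dv_*,\qquad \Pp_t(G):=\E_t[\one_G].
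\]
Let $f_0$ be a probability density with mean zero and $(|v|^2+|\log f_0|)f_0\in L^1$. A \emph{weak solution} is a family of probability densities $f(t)$, with $f(0)=f_0$ and locally bounded energy, such that for all $t\geq0$ and $\varphi\in C_c^2([0,\infty)\times\rr^3)$,
\begin{gather}
\E_t[\varphi]-\E_0[\varphi]=\int_0^t\E_{t'}[\pa_t\varphi+v_2\pa_{v_1}\varphi+\cA\varphi]\,dt',\label{weak}\\
\cH(f(t))+\int_0^tD(t')\,dt'\le\cH(f_0).\label{Hthm}
\end{gather}
Here $\cH(f)=\int f\log f$ and $D=\frac14\iiint B(f'f_*'-ff_*)\log\frac{f'f'_*}{ff_*}$. Such solutions exist (see the appendix). By cutting off, \eqref{weak} extends to $\varphi$ with $\nabla_v^2\varphi$ bounded and $|\varphi|+|\pa_t\varphi|\le C(1+|v|^2)$. Finally, let
\begin{equation}\label{exponents}
\beta:=\frac{1+2s}a>1,\qquad d_m:=\sum_{j\ge0}(m-2s-ja)_+,\qquad p:=2\beta+d_2 .
\end{equation}

\begin{thm}[{\bf Heating law}]\label{T1}
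Let $f$ be any weak solution to \eqref{eq}--\eqref{kernel}. There is $C$ such that the following holds for all large $t$.

(i) In regime (S1) we have $C^{-1}t^p\le\Theta(t)\le Ct^p$. If $\frac{2-2s}a$ is an integer, the upper bound is to be multiplied by $\log t$.

(ii) In regime (S2) we have $t^p(\log t)^{-C}\le\Theta(t)\le t^p(\log t)^{C}$.
\end{thm}

For the forces with $\alpha=4$, $3$, and $\frac73$, this gives $p=\frac{40}3$, $5$, and $3$. Closing the second moment equations on the assumption that the gas has a single velocity scale would instead give the exponent $6/a$, that is, $18$, $6$, and $3$.

\subsection{The Bulk and the Tail}
Our second result shows that there is indeed more than one velocity scale.

\begin{thm}[{\bf Bulk speed and moments}]\label{T2}
Let $f$ be as above. Let $\Lambda(t):=C$ in regime (S1) and $\Lambda(t):=(\log t)^C$ in regime (S2), with $C$ large enough (depending also on $m$). Then for all large $t$:

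(i) $\E_t\big[\big(t^{-\beta}|v_1|+t^{1-\beta}(|v_2|+|v_3|)\big)^m\big]\le\Lambda(t)$ when $0<m<2s$;

(ii) $\frac1t\int_0^t\Pp_{t'}\big(t^\beta/\Lambda(t)\le|u|\le t^\beta\Lambda(t)\big)\,dt'\ge C^{-1}$;

(iii) $\E_t[|v|^m]=t^{\beta m+d_m+o(1)}$ when $2s<m\le2$.
\end{thm}

So the bulk moves at speed $t^\beta$, which is faster than linear. Since $p>2\beta$, the distribution rescaled by the thermal speed $\sqrt{\Theta}$ converges to a Dirac mass.

The exponents have a simple interpretation. A molecule with speed $R$ is deflected by an angle at least $\theta$ at the rate $R^{-a}\theta^{-2s}$, and in time $t$ the shear converts this deflection into the speed $\theta Rt$. A deflection by $1/t$ therefore doubles the speed, and the balance $t\,R^{-a}t^{2s}=1$ gives $R=t^\beta$. A deflection of order one multiplies the energy by $t^2$. After $j$ such deflections, the next one has probability $t^{-2s-ja}$. It increases the mean energy as long as $2-2s-ja>0$, and this produces $d_2$. The growth of speeds through alternating collisions and free flights also underlies \cite{JNV3,MNV}.

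\medskip\noindent
{\bf Remarks.} 1. Our view of the shear as a spreading mechanism comes from the fast spreading scenario of He--Tadmor--Zlato\v s \cite{HTZ}. They show that a strong shear or hyperbolic flow spreads a density over an unbounded domain before a quadratic nonlinearity can act, by comparing the solution with the passive dynamics on one time window and then iterating. Here the spreading occurs in velocity space, with time in place of the flow amplitude as the large parameter. Their linear $L^1$--$L^\infty$ bound is not available here, because the only diffusion is the one generated by the nonlinearity. It is replaced by the nonlinear spreading estimate in Lemma \ref{Lspread}.

2. The proof of that lemma combines an interaction functional in the spirit of \cite{Bony,CKSTT} with Villani's use of entropy production to control weak collision terms \cite{Vil}. It also uses an elementary form of the angular smoothing of \cite{ADVW}. The balance between shear and diffusion in it is the one familiar from enhanced dissipation \cite{BCZ}.

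3. We do not treat $\gamma<-2$, that is, the forces with $2<\alpha<\frac73$. There our bound on collisions at small relative speeds is too weak. We also do not claim that the logarithms above are optimal.

\medskip
Section \ref{S2} contains the estimates common to both regimes. We find the speed of the bulk in Section \ref{S3} for (S1) and in Section \ref{S4} for (S2). The two theorems are proved in Section \ref{S5}, and weak solutions are constructed in the appendix.

\section{Fast Spreading in Velocity Space}\label{S2}

Constants in $\lesssim$ may depend on the kernel, on $f_0$, and on the order of the moment under consideration, but never on time. We write $\br y=(1+y^2)^{1/2}$. For $T\ge2$ we set
\begin{equation}\label{scales}
R:=T^\beta,\qquad Y:=R/T,\qquad L:=\log T,\qquad\text{so that}\qquad R^a=T^{1+2s},\quad TR^{2s-a}=Y^{2s}.
\end{equation}

\subsection{Estimates along the Linear Evolution}
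Let $\ell=\ell(t)$ be a constant multiple of $(1,T'-t,0)$, $e_2$, or $e_3$, for some $T'$. With $x_0\in\rr$, let
\[
x:=\ell\cdot v-x_0,\qquad x_*:=\ell\cdot v_*-x_0,\qquad H:=|\ell||u|,\qquad w:=\br x+\br{x_*}.
\]
Any $\varphi=\chi(x)$ solves the passive equation $\pa_t\varphi+v_2\pa_{v_1}\varphi=0$. Hence \eqref{weak} measures the deviation of $f$ from the passive dynamics:
\begin{equation}\label{dual}
\E_{t_2}[\chi(x)]-\E_{t_1}[\chi(x)]=\frac12\int_{t_1}^{t_2}\E_t\big[|u|^{-a}\cG\chi\big]dt,\qquad \cG\chi:=\int_{\mathbb S^2}b\,\delta\varphi\,d\sigma .
\end{equation}

\begin{lem}\label{Lcoll}
Let $0<m\le2$ and $|\chi^{(j)}(y)|\lesssim\br y^{m-j}$ for $j=0,1,2$.

(i) If $m\ne2s$, then $|\cG\chi|\lesssim\min\{H^2,H^{\max\{m,2s\}}\}$. If $m=2s$, then $|\cG\chi|\lesssim\min\{H^2,H^{2s}\log(2+H)\}$.

(ii) If $\chi\ge0$ is even and non-decreasing on $[0,\infty)$, and $H\ge2w$, then
\[
\cG\chi\ge c\int_{\br x/H}^1\chi(c\theta H)\,\theta^{-1-2s}d\theta-C\big(\br x^{m-2s}+\br{x_*}^{m-2s}\big)H^{2s}.
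\]
\end{lem}

\begin{proof}
Write $\sigma=\cos\theta\,\frac u{|u|}+\sin\theta\,\omega$, with $\omega\perp u$ a unit vector. A collision sends $(x,x_*)$ to $(x+h,x_*-h)$, where
\[
h=-(x-x_*)\sin^2\tfrac\theta2+h_1,\qquad h_1=\tfrac12|u|\sin\theta\;\ell\cdot\omega .
\]
We have $|h|\le\frac12\theta H$ and $|x-x_*|\le H$, and $h_1$ is odd in $\omega$.

(i) By Taylor's formula, the $\omega$-average of $\delta\varphi$ is $O(\theta^2H^2\sup|\chi''|)$, with the supremum taken over the $2H$-neighborhood of $x$. This gives $|\cG\chi|\lesssim H^2$, and we may now assume $H\ge1$. If $\max\{\br x,\br{x_*}\}\ge4H$, it also gives $|\cG\chi|\lesssim H^m$.

Otherwise we estimate the two particles separately. When $\theta H\le\br x$, the $\omega$-average of $\chi(x+h)-\chi(x)$ is $O(\theta^2H^2\br x^{m-2})$, because $\br x\le4H$. These angles contribute
\begin{equation}\label{smallangle}
O\big(\br x^{m-2s}H^{2s}\big).
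\end{equation}
When $\theta H>\br x$, we use $|\chi(x+h)|+|\chi(x)|\lesssim(\theta H)^m$. Its integral against $\theta^{-1-2s}d\theta$ over these angles is $O(H^m)$, $O(H^{2s})$, or $O(H^{2s}\log(2+H))$ when $m>2s$, $m<2s$, or $m=2s$, respectively. The same applies to $x_*$.

(ii) The small angles again contribute \eqref{smallangle}, and so does the term $-\chi(x)$ on the angles $\theta H>\br x$. The same holds for $x_*$, and we drop the remaining term $\chi(x_*-h)\ge0$. Since $|\ell\cdot u|\le w\le\frac12H$, the component of $\ell$ orthogonal to $u$ has length at least $\frac12|\ell|$. So for $\theta\le1$ we have $|h_1|\ge c\theta H$ on a fixed fraction of the circle of directions $\omega$. At least one of $\omega$ and $-\omega$ gives $|x+h|\ge|h_1|$. The $\omega$-average of $\chi(x+h)$ is therefore at least $c\chi(c\theta H)$.
\end{proof}

Take $\chi(y)=y^2$ and $\ell=(1,T'-t,0),e_2,e_3$, with $T'\le T$. Then (i) and H\"older's inequality show that $X:=\sup_{t\le T}\E_t[|v|^2]$ satisfies $X\lesssim T^2+T^3X^{1-a/2}$. Hence
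\begin{equation}\label{crude}
\sup_{t\le T}\E_t[|v|^2]\lesssim T^{6/a}.
\end{equation}

\subsection{Entropy Estimates}
Let $F:=ff_*$ and $F':=f'f_*'$, and recall that $\iiint B(\sqrt{F'}-\sqrt F)^2\le D$. We set
\[
\cE:=1+\int_0^TD\,dt,\qquad Z:=\int_0^T\E_t\big[\min\{|u|^{4-a},|u|^{2s-a}\}\big]dt<\infty .
\]

\begin{lem}\label{Lent}
(i) If $\nabla^2\varphi$ is bounded and $I\subseteq[0,\infty)$ is an interval, then
\[
\big|\E_t[\one_{|u|\in I}\,\cA\varphi]\big|\lesssim D(t)^{1/2}\,\E_t\Big[\one_{|u|\in I}\int B|\delta\varphi|^2d\sigma\Big]^{1/2}.
\]

(ii) Assume that $\E_t[|v-v_0|^k]\le M$ for some $k>0$, $v_0\in\rr^3$, and $M\ge2$. Then $\int_0^tD\lesssim\log M$, and the $f(t)$-mass $\mu$ of any ball $U$ satisfies
\[
\mu\log(1/|U|)\le C+C(1-\mu)\log M .
\]
In particular, $\cE\lesssim L$ by \eqref{crude}.
\end{lem}

\begin{proof}
(i) Restrict to $\theta\ge\epsilon$. The pre-post collisional change of variables preserves $|u|$ and $\theta$ and changes the sign of $\delta\varphi$. So it allows us to replace $F$ by
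\[
\tfrac12(F-F')=\tfrac12(\sqrt F-\sqrt{F'})(\sqrt F+\sqrt{F'}).
\]
Now apply the Cauchy--Schwarz inequality and let $\epsilon\to0$.

(ii) We have $\cH(f)\ge\int f\log g$ for each probability density $g$. Use this with $g_1=c_kM^{-3/k}e^{-|v-v_0|^k/M}$ and with $\frac12g_1+\frac1{2|U|}\one_U$, and then apply \eqref{Hthm}.
\end{proof}

\subsection{The Spreading Estimate}
The next lemma bounds the total time
\[
J(r):=\int_0^T\Pp_t(r\le|u|<2r)\,dt
\]
that two independent molecules spend at relative speed about $r$. If $u_2$ is not small, the shear separates them. If $u_2$ is small, their collisions produce entropy. Let
\begin{equation}\label{eta}
\eta:=s(1-1/\beta)>0,\qquad\text{so that}\qquad R^\eta=Y^s,\qquad 1/\beta=a-2s+2\eta .
\end{equation}

\begin{lem}\label{Lspread}
We have
\begin{align}
J(r)&\lesssim\cE\,r^{1/\beta}+(\cE Z)^{1/2}r^{1/\beta-\eta}&&\text{for }r\ge1,\label{Jlarge}\\
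J(r)&\lesssim\cE+(\cE Z)^{1/2}r^{-2}&&\text{for }r\le1.\label{Jsmall}
\end{align}
\end{lem}

\begin{proof}
Let $0<\vartheta\le\frac18$ and $\rho:=\vartheta r$, and define $J^\sharp$ like $J(r)$ but with the added condition $|u_2|\ge\rho$.

\smallskip
\textbf{Step 1: Pairs with small $u_2$.} Let $\hat u=u/|u|$. When $|\hat u_2|<\vartheta$, the set
\[
\Gamma(\hat u):=\{\sigma\in\mathbb S^2:\ |\sigma-\hat u|\le4\vartheta,\ |\sigma_2|\ge\vartheta\}
\]
has measure comparable to $\vartheta^2$, and $b\gtrsim\vartheta^{-2-2s}$ on it. Average the inequality $F\le2F'+2(\sqrt{F'}-\sqrt F)^2$ over $\sigma\in\Gamma(\hat u)$, and integrate over the pairs with $r\le|u|<2r$ and $|\hat u_2|<\vartheta$.

The second term gives at most $C\vartheta^{2s}r^aD$. In the first term we change variables to $(v',v_*',\hat u)$. Each $\sigma$ belongs to $\Gamma(\hat u)$ only for a set of $\hat u$ of measure $O(\vartheta^2)$, and $|v_2'-v_{*2}'|\ge\rho$. Integration in time now yields
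\begin{equation}\label{slab}
J(r)\lesssim J^\sharp+\vartheta^{2s}r^a\cE .
\end{equation}

\smallskip
\textbf{Step 2: Pairs with large $u_2$.} The function $\psi(u):=\arctan(u_1/r)\arctan(u_2/\rho)$ is even, and it is bounded along with all its derivatives. So $\varphi(t):=\psi*f(t)$ is locally Lipschitz in time with values in $C_b^2$, and \eqref{weak} gives
\[
\E_T[\psi(u)]-\E_0[\psi(u)]=\int_0^T\E_t[u_2\pa_1\psi(u)]\,dt+2\int_0^T\E_t[\cA\varphi(t)]\,dt .
\]
The left-hand side is bounded. We have $u_2\pa_1\psi\ge0$ everywhere, and $u_2\pa_1\psi\gtrsim\vartheta$ when $|u_1|\le2r$ and $|u_2|\ge\rho$.

Since $\|\nabla^j\varphi\|_\infty\lesssim\rho^{-j}$ for $j\le2$ and collisions conserve momentum, we have
\[
|\delta\varphi|\lesssim\min\{1,\ \theta|u|/\rho,\ \theta|u|^2/\rho^2\}.
\]
It follows that
\[
\int b|\delta\varphi|^2d\sigma\lesssim\min\{(|u|/\rho)^4,(|u|/\rho)^{2s}\}\le\max\{\rho^{-4},\rho^{-2s}\}\min\{|u|^4,|u|^{2s}\}.
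\]
Lemma \ref{Lent}(i) now shows that
\begin{equation}\label{mor}
J^\sharp\lesssim\vartheta^{-1}\big(1+(\cE Z)^{1/2}\max\{\rho^{-2},\rho^{-s}\}\big).
\end{equation}

To conclude, use \eqref{slab} and \eqref{mor} with $\vartheta=\frac18r^{-1/\beta}$ when $r\ge1$, noting that $a-2s/\beta=1/\beta$, and with $\vartheta=\frac18$ when $r\le1$.
\end{proof}

\subsection{A Moment Inequality}
For $0<m\le2$, let $\cM_m$ be the supremum of $\E_t[\br{\ell\cdot v}^m]$ over $0\le t\le T'\le T$ and over the three vectors
\begin{equation}\label{ells}
\ell=R^{-1}(1,T'-t,0),\qquad \ell=Y^{-1}e_2,\qquad \ell=Y^{-1}e_3 .
\end{equation}
All of them satisfy $|\ell|\lesssim Y^{-1}$. Also let
\[
I_k=I_k(T):=\int_0^T\E_t[\one_{|u|\ge1}|u|^k]\,dt,\qquad \epsilon_T:=Y^{-2}\min\{T,(\cE Z)^{1/2}\}.
\]
Taking $T'=t$ shows that
\begin{equation}\label{IM}
\sup_{t\le T}\E_t[|v|^k]\lesssim R^k\cM_k\qquad\text{and}\qquad I_k\lesssim TR^k\cM_k\qquad\text{for }0<k\le2 .
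\end{equation}

\begin{lem}\label{Lmom}
Let $\chi=\br\cdot^m$ and let $\ell$ be from \eqref{ells}. The pairs with $|u|<1$ contribute $O(\epsilon_T)$ to \eqref{dual}. Moreover, with $m':=\max\{m,2s\}$,
\[
\cM_m\lesssim1+\epsilon_T+Y^{-m'}I_{m'-a}\quad\text{if }m\ne2s,\qquad\qquad \cM_{2s}\lesssim1+\epsilon_T+LY^{-2s}I_{2s-a}.
\]
\end{lem}

\begin{proof}
We have $\|\nabla^2\varphi\|_\infty\lesssim Y^{-2}$. So for $|u|<1$ we have both $|\cA\varphi|\lesssim Y^{-2}$ and $|\delta\varphi|\lesssim\theta|u|^2Y^{-2}$. The first claim follows from these bounds and Lemma \ref{Lent}(i).

The initial values $\E_0[\chi(x)]$ are bounded because $\beta>1$. For $|u|\ge1$ we use Lemma \ref{Lcoll}(i) with $H\lesssim|u|/Y$. When $m=2s$, we also use
\[
H^{2s}\log(2+H)\lesssim_n LH^{2s}+T^{-n}H^2 .
\]
For a large fixed $n$, the last term contributes $O(1)$ by \eqref{crude}.
\end{proof}

\section{Moderately Soft Regime}\label{S3}

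\begin{prop}\label{P1}
Assume (S1). For all large $T$ we have $\epsilon_T\lesssim1$, $I_{2s-a}\lesssim Y^{2s}$, and $\cM_m\lesssim1$ for $m<2s$. Moreover, there is $C$ such that
\begin{equation}\label{bulk1}
\Pp_t(R/C\le|u|\le CR)\ge C^{-1}\qquad\text{for all }t\in[T/2,T].
\end{equation}
\end{prop}

\begin{proof}
Let $k:=2s-a>0$ and $A(t):=\E_t[|u|^k]$. This is the strength of the diffusion that collisions generate. The difficulty is the lower bound, because $A$ might be carried by a few fast molecules while the others remain slow. We rule this out on a single time window, and then iterate.

\smallskip
\textbf{Step 1: Upper bounds.} By \eqref{scales} we have $Y^{2s}\ge T$, so $\epsilon_T\le1$. For $m\in(k,2s)$, Lemma \ref{Lmom}, \eqref{IM}, and \eqref{scales} give
\[
\cM_m\lesssim1+\cM_k\le1+\cM_m^{k/m}.
\]
Hence $\cM_m\lesssim1$. H\"older's inequality extends this to smaller $m$, and then $I_k\lesssim TR^k=Y^{2s}$.

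\smallskip
\textbf{Step 2: One window.} We claim that there is $C_1$ with the following property. If $0\le t_0<t_1$ and
\begin{equation}\label{window}
S:=\Big(\int_{t_0}^{t_1}\br{t_1-t}^{2s}A(t)\,dt\Big)^{1/2s}\ge C_1\br{t_1-t_0}^{1+1/a},\qquad\text{then}\qquad A(t_1)\ge S^k/C_1 .
\end{equation}

We may assume that $A(t_1)\le S^k$. Let $\ell:=S^{-1}(1,t_1-t,0)$. By averaging over $x_0=v_{*1}/S$, we can choose $x_0$ so that
\begin{equation}\label{center}
\E_{t_1}[|x|^k]\le S^{-k}A(t_1)\le1 .
\end{equation}
The measure $d\nu:=|u|^{-a}H^{2s}ff_*\,dv\,dv_*\,dt$ on $[t_0,t_1]\times\rr^6$ has mass $1$, by the definition of $S$. So \eqref{dual} and Lemma \ref{Lcoll}(i), with $\chi=\br\cdot^k$, show that $\E_t[\br x^k]\lesssim1$ on the whole window. Hence there is $C_2$ such that $\Pp_t(\br x\le C_2)\ge\frac12$ there.

Integrate the inequality $|v_*-v_{**}|^k\le2^k(|v-v_*|^k+|v-v_{**}|^k)$ against $\one_{\br x\le C_2}f(v)f(v_*)f(v_{**})$. This gives $A(t)\lesssim\E_t[\one_{\br x\le C_2}|u|^k]$, and so
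\begin{equation}\label{share}
\nu(\br x\le C_2)\ge c_2>0 .
\end{equation}
Let $N>2C_2$ be a large number. Since $|u|^{-a}H^{2s}=|\ell|^aH^k$, we also have
\begin{equation}\label{bad}
\mu:=\nu(H<Nw)\le N^k\int_{t_0}^{t_1}|\ell|^a\,\E_t[w^k]\,dt\lesssim N^k\br{t_1-t_0}^{1+a}S^{-a}\le N^kC_1^{-a}.
\end{equation}

Now we use the test function
\[
\chi_N(y):=\frac{\br y^{2s}}{1+N^{-2s}\br y^{2s}} .
\]
It satisfies the hypotheses of Lemma \ref{Lcoll} with $m=2s$, uniformly in $N$, and $\chi_N(y)\ge\frac12\br y^{2s}$ when $\br y\le N$. If $H\ge Nw$, we apply Lemma \ref{Lcoll}(ii) and keep only the angles with $C_2\le\theta H\le N/2$. This yields
\[
\cG\chi_N\ge\Big(c\,\one_{\br x\le C_2}\log\frac N{2C_2}-C\Big)H^{2s},
\]
with $c,C$ independent of $N$. If $H<Nw$, then Lemma \ref{Lcoll}(i) with $m=k$ gives $\cG\chi_N\ge-C_NH^{2s}$. Hence \eqref{dual}, \eqref{share}, and \eqref{bad} show that
\[
2\,\E_{t_1}[\chi_N(x)]\ge c(c_2-\mu)\log\frac N{2C_2}-C-C_N\mu .
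\]
We first fix $N$ large and then $C_1$ large, so that $\E_{t_1}[\chi_N(x)]\ge3$. Since $\chi_N(y)\le2+N^{2s}|y|^k$, we get $\E_{t_1}[|x|^k]\ge N^{-2s}$. Taking also $C_1\ge N^{2s}$, we obtain \eqref{window} from \eqref{center}.

\smallskip
\textbf{Step 3: A first window.} We show that
\begin{equation}\label{seed}
\sup_{t_0\ge0}\int_{t_0}^{t_0+1}A(t)\,dt=\infty .
\end{equation}
If not, then $Z\lesssim T$, and there is $M$ such that $A(t)\le M$ for at least half of the times $t\in[0,T]$, for each $T\geq2$. At such a time, $\E_t[|v-v_0|^k]\le M$ for some $v_0$.

Lemma \ref{Lent}(ii) then shows that $\int_0^\infty D<\infty$, and that small balls carry uniformly small mass at these times. So there is a fixed $r_0>0$ such that $\Pp_t(r_0\le|u|\le1/r_0)\ge\frac12$ at these times. But Lemma \ref{Lspread} now gives $J(r)=O(\sqrt T)$ for each fixed $r$. This is a contradiction for large $T$.

\smallskip
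\textbf{Step 4: Iteration.} Let $A_0$ be large, and use \eqref{seed} to pick $t_0$ with $\int_{t_0}^{t_0+1}A\ge A_0$. Let $\tau_j:=2^j$, and let $S_j$ be the quantity $S$ for the window $[t_0,t_0+\tau_j]$. Note that $S$ is non-decreasing in $t_1$. We claim that for all $j\ge0$,
\begin{equation}\label{induct}
S_j\ge\max\{A_0^{1/2s},\,c_1\tau_j^\beta\},
\end{equation}
where $c_1>0$ is small and independent of $A_0$.

In regime (S1) we have $\beta>1+1/a$. So once $c_1$ is fixed, we can take $A_0\geq 1$ so large that the right-hand side of \eqref{induct} exceeds $C_1(3\tau_j)^{1+1/a}$ for all $j$. The claim holds for $j=0$. If it holds for $j$, then \eqref{window} gives $A\ge S_j^k/C_1$ on $[t_0+\tau_j,t_0+\tau_{j+1}]$. Therefore
\[
S_{j+1}^{2s}\ge c\,\tau_j^{1+2s}S_j^k\ge c\,c_1^k\tau_j^{2s\beta}\ge(c_1\tau_{j+1}^\beta)^{2s},
\]
provided $c_1^a\le2^{-2s\beta}c$. This proves \eqref{induct}, and it also shows that $A(t)\gtrsim t^{\beta k}$ for all large $t$.

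Finally, fix $m\in(k,2s)$. For $t\in[T/2,T]$ we now have $\E_t[|u|^k]\gtrsim R^k$ and $\E_t[|u|^m]\lesssim R^m$. So for large $C$, the pairs with $|u|\notin[R/C,CR]$ carry at most half of $\E_t[|u|^k]$. This yields \eqref{bulk1}.
\end{proof}

\section{Very Soft Regime}\label{S4}

Now the diffusion generated by collisions is strongest for pairs with small relative speed. Even the upper bounds therefore depend on fast spreading. Let $\kappa:=1/\beta-\eta=a-2s+\eta>0$.

\begin{prop}\label{P2}
Assume (S2). For all large $T$ we have
\begin{equation}\label{spread}
J(r)\lesssim LT\,(r/R)^\kappa\qquad\text{for }1\le r\le R .
\end{equation}
Also $\epsilon_T\lesssim1$, $I_k\lesssim LTR^k$ for $2s-a\le k\le0$, and $\cM_m\lesssim L$ for $m<2s$. Moreover, there is $C$ such that
\begin{equation}\label{bulk2}
\int_0^T\Pp_t(RL^{-C}\le|u|\le RL^C)\,dt\ge T/C .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: Upper bounds.} We split $Z$ according to the dyadic size $r$ of $|u|$, and recall that $\cE\lesssim L$.

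The pairs with $|u|\le1/T$ contribute at most $T^{a-3}\le1$. The pairs with $|u|\ge R$ contribute at most $TR^{2s-a}=Y^{2s}$. For the others we use Lemma \ref{Lspread}, together with $a\le2$ and \eqref{eta}:
\begin{align*}
\sum_{1/2T\le r\le1}r^{4-a}J(r)&\lesssim L+L(LZ)^{1/2},\\
\sum_{1\le r\le R}r^{2s-a}J(r)&\lesssim\sum_{1\le r\le R}\big(Lr^{2\eta}+(LZ)^{1/2}r^\eta\big)\lesssim LY^{2s}+(LZ)^{1/2}Y^s .
\end{align*}
Since $L\lesssim Y^s$, we get $Z\lesssim LY^{2s}+(LZ)^{1/2}Y^s$. Hence
\begin{equation}\label{Zbound}
Z\lesssim LY^{2s}.
\end{equation}
Then $\epsilon_T\lesssim LY^{s-2}\lesssim1$. Inserting \eqref{Zbound} into \eqref{Jlarge} gives $J(r)\lesssim LY^sr^\kappa$ for $1\le r\le R$. This is \eqref{spread}, because $R^\kappa=T/Y^s$.

If $2s-a\le k\le0$, then $k+\kappa\ge\eta>0$. Summing \eqref{spread} over dyadic $r$, and bounding $|u|^k$ by $R^k$ when $|u|\ge R$, we obtain $I_k\lesssim LTR^k$. Lemma \ref{Lmom} now gives $\cM_m\lesssim L$ for $m<2s$.

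\smallskip
\textbf{Step 2: Proof of \eqref{bulk2}.} Apply Lemma \ref{Lent}(ii) to balls of radius $T^{-1/8}$, with $M$ from \eqref{crude}. For large $T$, each of them has mass at most $1-c$ at any $t\le T$. Hence
\[
\int_0^T\Pp_t(|u|\ge T^{-1/8})\,dt\ge cT .
\]
It remains to discard three ranges of $|u|$. We have $Y^{2s}\le T$ by \eqref{scales}, so \eqref{Jsmall} and \eqref{Zbound} show that $T^{-1/8}\le|u|\le1$ contributes $O(LT^{3/4})$. By \eqref{spread}, the range $1\le|u|\le RL^{-C}$ contributes $O(TL^{1-C\kappa})$. By \eqref{IM} and $\cM_s\lesssim L$, the range $|u|\ge RL^C$ contributes $O(TL^{1-Cs})$. All three are $o(T)$ when $C$ is large.
\end{proof}

\section{Growth of the Temperature}\label{S5}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Parts (i) and (ii) of Theorem \ref{T2} are contained in Propositions \ref{P1} and \ref{P2}. It remains to estimate the moments of order $m\in(2s,2]$. We will repeatedly use that
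\begin{equation}\label{rec}
TY^{-m}R^{m-a}=T^{m-2s}\qquad\text{and}\qquad d_m=m-2s+d_{m-a}\qquad\text{for }m\ge2s,
\end{equation}
and that $d_k=0$ for $k\le2s$.

\smallskip
\textbf{Step 1: Upper bounds.} Lemma \ref{Lmom} and the two propositions give $\cM_{2s}\lesssim L$ in regime (S1) and $\cM_{2s}\lesssim L^2$ in regime (S2). Now let $m>2s$. If $m>a$, then Lemma \ref{Lmom}, \eqref{IM}, and \eqref{rec} give
\[
\cM_m\lesssim1+T^{m-2s}\cM_{m-a}.
\]
If $m\le a$, then we are in regime (S2), and the bound on $I_{m-a}$ in Proposition \ref{P2} gives $\cM_m\lesssim LT^{m-2s}$. By induction in steps of length $a$,
\begin{equation}\label{upper}
\cM_m\lesssim L^2T^{d_m}\qquad\text{for }0<m\le2 .
\end{equation}
In regime (S1), the factor $L^2$ can be replaced by $L$ if $m-2s$ is a non-negative integer multiple of $a$, and by $1$ otherwise. With \eqref{IM}, this proves all the upper bounds in both theorems.

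\smallskip
\textbf{Step 2: A lower bound for one generation.} Fix $m\in(2s,2]$, and let $\chi=\br\cdot^m$, $\ell=R^{-1}(1,T-t,0)$, and $x_0=0$. If $H\ge Nw$ for a large enough constant $N$, then Lemma \ref{Lcoll}(ii) gives
\[
\cG\chi\ge cH^m-Cw^{m-2s}H^{2s}\ge\tfrac c2H^m .
\]
If $H<Nw$, then Lemma \ref{Lcoll}(i) gives $|\cG\chi|\lesssim H^m$. So in both cases
\[
\cG\chi\ge cH^m-C\min\{H,w\}^m .
\]
We use this for $|u|\ge1$, and Lemma \ref{Lmom} for $|u|<1$. Since $H\ge|u|/2Y$ when $t\le T/2$, we obtain from \eqref{dual} that
\begin{equation}\label{lower}
\E_T[\br{v_1/R}^m]\ge c\,Y^{-m}I_{m-a}(T/2)-C\mathcal R-C,
\end{equation}
where
\[
\mathcal R:=\int_0^T\E_t\big[\one_{|u|\ge1}|u|^{-a}\min\{H,w\}^m\big]dt .
\]
We claim that for some $\delta_0>0$,
\begin{equation}\label{err}
\mathcal R\lesssim T^{d_m-\delta_0}.
\end{equation}

If $m>a$, then $|u|^{-a}\min\{H,w\}^m\le|\ell|^aw^{m-a}$. Since $TY^{-a}=T^{a-2s}$, we get from \eqref{upper} and \eqref{rec} that
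\[
\mathcal R\lesssim T^{a-2s}\cM_{m-a}\lesssim L^2T^{d_m-(m-a)} .
\]

If $m\le a$, then we are in regime (S2) and $d_m=m-2s$. Let $r_1:=RT^{-\delta}$, with $\delta>0$ small. By \eqref{spread}, the pairs with $|u|\le r_1$ contribute at most
\[
CY^{-m}\sum_{1\le r\le r_1}r^{m-a}J(r)\lesssim LT^{d_m-\delta(m-2s+\eta)} .
\]
For $|u|\ge r_1$ we use $\min\{H,w\}^m\le H^{m-s}w^s$. These pairs contribute at most
\[
CTY^{s-m}r_1^{m-s-a}\cM_s\lesssim LT^{d_m-s+\delta(a+s-m)} .
\]
This proves \eqref{err}.

\smallskip
\textbf{Step 3: Iteration over generations.} Let $\Lambda$ denote a constant in regime (S1) and a power of $L$ in regime (S2), which may change from line to line. We show that for all large $T$,
\begin{equation}\label{Ik}
I_k(T)\ge\Lambda^{-1}TR^kT^{d_k}\qquad\text{for }2s-a<k\le2 .
\end{equation}
For $k\le2s$ this follows from \eqref{bulk1} or \eqref{bulk2}.

Let $m\in(2s,2]$ and assume \eqref{Ik} for $k=m-a$. By \eqref{rec}, the first term on the right-hand side of \eqref{lower} is at least $\Lambda^{-1}T^{d_m}$. It dominates the other two, by \eqref{err} and $d_m>0$. Hence for all large $T$,
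\begin{equation}\label{final}
\E_T[|v_1|^m]\ge\Lambda^{-1}R^mT^{d_m}.
\end{equation}

Since $\cM_s\lesssim\Lambda$, we have $\Pp_T(|v_*|\le\Lambda R)\ge\frac12$. Integrating $|v|^m\lesssim|u|^m+|v_*|^m$ over this event gives
\[
\E_T[|v|^m]\lesssim\E_T[|u|^m]+(\Lambda R)^m .
\]
As $d_m>0$, the bound \eqref{final} therefore also holds with $|u|$ in place of $|v_1|$. Integrating it in time yields \eqref{Ik} for $k=m$.

After finitely many steps we obtain \eqref{final} for any given $m\in(2s,2]$. This is the lower bound in Theorem \ref{T2}(iii). For $m=2$ it is the lower bound in Theorem \ref{T1}.
\end{proof}

\appendix
\section{Existence of Weak Solutions}

The construction below is that of Villani \cite{Vil}, with the shear added.

\begin{thm}
Assume \eqref{kernel} with $0<s<1$ and $0<a\le2$. For each probability density $f_0$ with $(|v|^2+|\log f_0|)f_0\in L^1$, there is a global weak solution to \eqref{eq}.
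\end{thm}

\begin{proof}
Let $B_n:=\min\{B,n\}$. The corresponding collision operator is a bounded quadratic map on $L^1((1+|v|^2)dv)$, and the shear flow preserves Lebesgue measure. So the classical iteration for bounded kernels \cite{Ark}, carried out along the characteristics, gives global solutions $f_n\ge0$ of unit mass that satisfy \eqref{weak} and \eqref{Hthm} with $B_n$. Collisions conserve energy, so
\[
\frac d{dt}\int|v|^2f_n=2\int v_1v_2f_n\le\int|v|^2f_n .
\]
The energies and entropies are therefore bounded uniformly in $n$ on bounded time intervals.

We also have $|\cA_n\varphi|\lesssim\|\nabla^2\varphi\|_\infty|u|^{2-a}$ uniformly in $n$, so the functions $t\mapsto\int\varphi f_n(t)$ are equicontinuous. By the Dunford--Pettis theorem, along a subsequence $f_n(t)\rightharpoonup f(t)$ in $L^1(\rr^3)$ for each $t$. Then also $f_nf_{n*}\rightharpoonup ff_*$ in $L^1(\rr^6)$.

Since $\cA_n\varphi\to\cA\varphi$ almost everywhere and $0\le2-a<2$, we can pass to the limit in \eqref{weak}. The entropy is convex in $f$, and the entropy production with a fixed kernel $B_{n_0}$ is convex in $ff_*$. Weak lower semicontinuity and Fatou's lemma give \eqref{Hthm} with $B_{n_0}$, and we let $n_0\to\infty$.
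\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani, and B. Wennberg, Entropy dissipation and long-range interactions, \emph{Arch. Ration. Mech. Anal.} 152 (2000), 327--355.

\bibitem{Ark} L. Arkeryd, On the Boltzmann equation, I and II, \emph{Arch. Ration. Mech. Anal.} 45 (1972), 1--34.

\bibitem{BCZ} J. Bedrossian and M. Coti Zelati, Enhanced dissipation, hypoellipticity, and anomalous small noise inviscid limits in shear flows, \emph{Arch. Ration. Mech. Anal.} 224 (2017), 1161--1204.

\bibitem{BNV} A. Bobylev, A. Nota, and J. J. L. Vel\'azquez, Self-similar asymptotics for a modified Maxwell--Boltzmann equation in systems subject to deformations, \emph{Comm. Math. Phys.} 380 (2020), 409--448.

\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (1987).

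\bibitem{CGN} F.-U. Caja-Lopez, M. P. Gualdani, and A. Nota, The Landau equation: well-posedness and singularities of homoenergetic solutions, arXiv:2611.05236.

\bibitem{Cer} C. Cercignani, Existence of homoenergetic affine flows for the Boltzmann equation, \emph{Arch. Ration. Mech. Anal.} 105 (1989), 377--387.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\rr^3$, \emph{Comm. Pure Appl. Math.} 57 (2004), 987--1014.

\bibitem{DL1} R. Duan and S. Liu, The Boltzmann equation for uniform shear flow, \emph{Arch. Ration. Mech. Anal.} 242 (2021), 1947--2002.

\bibitem{DL2} R. Duan and S. Liu, Uniform shear flow via the Boltzmann equation with hard potentials, \emph{Discrete Contin. Dyn. Syst.}

\bibitem{Gal} V. S. Galkin, On a class of solutions of Grad's moment equations, \emph{J. Appl. Math. Mech.} 22 (1958), 532--536.

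\bibitem{GS} V. Garz\'o and A. Santos, \emph{Kinetic Theory of Gases in Shear Flows}, Kluwer, 2003.

\bibitem{HTZ} S. He, E. Tadmor, and A. Zlato\v s, On the fast spreading scenario, arXiv:2104.00701.

\bibitem{JNV1} R. D. James, A. Nota, and J. J. L. Vel\'azquez, Self-similar profiles for homoenergetic solutions of the Boltzmann equation: particle velocity distribution and entropy, \emph{Arch. Ration. Mech. Anal.} 231 (2019), 787--843.

\bibitem{JNV2} R. D. James, A. Nota, and J. J. L. Vel\'azquez, Long-time asymptotics for homoenergetic solutions of the Boltzmann equation: collision-dominated case, \emph{J. Nonlinear Sci.} 29 (2019), 1943--1973.

\bibitem{JNV3} R. D. James, A. Nota, and J. J. L. Vel\'azquez, Long time asymptotics for homoenergetic solutions of the Boltzmann equation. Hyperbolic-dominated case, \emph{Nonlinearity} 33 (2020), 3781--3815.

\bibitem{K1} B. Kepka, Self-similar profiles for homoenergetic solutions of the Boltzmann equation for non-cutoff Maxwell molecules, arXiv:2103.10744.

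\bibitem{K2} B. Kepka, Longtime behavior of homoenergetic solutions in the collision dominated regime for hard potentials, \emph{Pure Appl. Anal.} 6 (2024), 415--454.

\bibitem{MNV} N. Miele, A. Nota, and J. J. L. Vel\'azquez, Asymptotic velocity profiles for homoenergetic Rayleigh--Boltzmann flows under dominant shear, arXiv:2506.15449.

\bibitem{NV} A. Nota and J. J. L. Vel\'azquez, Non Maxwellian long-time asymptotics for homoenergetic Boltzmann flows under strong shear, arXiv:2605.27695.

\bibitem{Tru} C. Truesdell, On the pressures and the flux of energy in a gas according to Maxwell's kinetic theory, II, \emph{J. Rational Mech. Anal.} 5 (1956), 55--128.

\bibitem{Vil} C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, \emph{Arch. Ration. Mech. Anal.} 143 (1998), 273--307.

\end{thebibliography}

\end{document}
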